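# The end of the Fröhlich polaron band in $d=3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The energy-momentum relation of the three-dimensional Fröhlich polaron was recently shown to reach the essential spectrum at a finite momentum $P_c(\alpha)$, with no estimate on $P_c$. We prove that $P_c$ is comparable to the square root of the effective mass, uniformly in the coupling $\alpha$, and we find its asymptotics for $\alpha\to0$ and $\alpha\to\infty$. At strong coupling $P_c\sim\sqrt{2m_{\rm LP}}\,\alpha^2$, where $m_{\rm LP}$ is the Landau–Pekar constant. For every $\alpha$ we also show that a ground state exists exactly when $|P|<P_c$, that the band meets the continuum quadratically, and that the quasi-particle weight vanishes linearly. The main tool is an exact decomposition of the energy according to the phonon whose momentum is nearest to the total momentum.

## 1. Introduction and main results

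An electron in a polar crystal moves together with a cloud of optical phonons. At total momentum $P\in\mathbb R^3$ and coupling $\alpha>0$, this system is described by

$$H(P)=\tfrac12(P-P_{\rm f})^2+\mathcal N-\Phi(g),\qquad g(k)=\frac{\sqrt\alpha}{\sqrt2\,\pi|k|}.$$

Here $P_{\rm f}$ and $\mathcal N$ are the phonon momentum and number operators, and $\Phi(g)=a(g)+a^*(g)$. The sign of $\Phi(g)$ is a convention, since conjugation with $(-1)^{\mathcal N}$ reverses it.

Let $E(P)=\inf\operatorname{spec}H(P)$ and $E_0=E(0)$. In every fiber the essential spectrum starts at $E_*=E_0+1$. The function $E$ is radial and non-decreasing in $|P|$, so the isolated band ends at

$$P_c(\alpha)=\sup\{|P|:E(P)<E_*\}.$$

Schmidt [Sch] proved that $P_c(\alpha)<\infty$ for all $\alpha$ and left its size open. Polzer [Po1] had shown that $P_c\ge\sqrt{2m_{\rm eff}}$, where $m_{\rm eff}$ is the effective mass. Our first result says that this lower bound has the correct order for all $\alpha$ and is asymptotically exact at both ends of the coupling range.

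Put $m_{\rm LP}=\lim_{\alpha\to\infty}\alpha^{-4}m_{\rm eff}(\alpha)$. In our units $m_{\rm LP}=\frac{8\pi}3\int|\varphi|^4$, where $\varphi$ is a normalized minimizer of $\frac12\int|\nabla\varphi|^2-\iint|\varphi(x)|^2|\varphi(y)|^2|x-y|^{-1}$.

**Theorem 1.1.** *There are numerical constants $C,w>0$ such that the following hold.*

*(a) For every $\alpha>0$,*
$$\sqrt{2m_{\rm eff}(\alpha)}\le P_c(\alpha)\le C\sqrt{m_{\rm eff}(\alpha)},\qquad C^{-1}(1+\alpha^2)\le P_c(\alpha)\le C(1+\alpha^2).$$

*(b) As $\alpha\to\infty$,*
$$P_c(\alpha)=\sqrt{2m_{\rm LP}}\;\alpha^2\,\bigl(1+O(\alpha^{-w})\bigr).$$

*(c) As $\alpha\to0$,*
$$P_c(\alpha)=\sqrt2+\Bigl(\frac\pi2-1\Bigr)\alpha+O(\alpha^{7/6}).$$

The second result describes how the band ends. For $|P|<P_c$, let $\psi_P$ be the normalized ground state and let $Z(P)=|\langle\Omega,\psi_P\rangle|^2$ be its weight on the vacuum $\Omega$.

**Theorem 1.2.** *Let $\alpha>0$. Then $H(P)$ has a ground state if and only if $|P|<P_c$. Moreover, the limits*
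$$\lim_{|P|\uparrow P_c}\frac{E_*-E(P)}{(P_c-|P|)^2},\qquad\lim_{|P|\uparrow P_c}\frac{Z(P)}{P_c-|P|}$$
*exist and are finite and strictly positive. The function $E$ is $C^1$ on $\mathbb R^3$, and it is not $C^2$ across $|P|=P_c$.*

The exponent $w$ comes from the strong-coupling results we cite. We do not claim that the error terms in Theorem 1.1 are optimal.

### 1.1. Related work

Finiteness of $P_c$ in three dimensions was predicted by Feynman [Fe]. In one and two dimensions the band never ends [Sp]. At weak coupling, finiteness was proved by Dahlbæk [Da]; see also [AMZ] for regular form factors and [Mi] for the absence of excited bands.

The closest work is [Sch]. We take three ideas from it: states near the threshold consist of a slow polaron and one hard phonon; the local integrability of $|q|^{-2}$ is the decisive input; and the remaining states can be sorted by the number of phonons above a cutoff. We do not use the theorem of [Sch] or its projection onto the one-phonon channel.

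At strong coupling, [BS] and [MMS] show that $E(P)-E_0$ is within $O(\alpha^{-w})$ of $\min\{|P|^2/(2m_{\rm LP}\alpha^4),1\}$. This locates the bend of the band. It gives no upper bound on $P_c$, because the band could continue just below $E_*$. Theorem 1.1(b) rules this out, and a bound from [BS] for a truncated model is an essential input. The existence of the limit $m_{\rm LP}$ is due to [BS, Br].

Absence of a ground state for $|P|>P_c$ is proved in [Po1]; see also [Po2]. With an ultraviolet cutoff, Møller [Mø] also covers $|P|=P_c$, and our short argument at that point is of the same kind. The quadratic approach to the threshold and the coefficient in Theorem 1.1(c) are known in the physics literature within one-phonon approximations [GS, Section VI]; see [LR] for a review of threshold effects. We know of no earlier proof of the two limits in Theorem 1.2 at general coupling.

### 1.2. Proof strategy

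If a configuration contains phonons near $P$, we remove the nearest one, say with momentum $P-q$. This maps the state isometrically to a family of vectors $u(q)$ in the fibers $q$. The energy above $E_*$ becomes $\int(H(q)-E_0)[u(q)]\,dq$ plus a single cross term. The decomposition is analogous to the predictable representation in stochastic calculus, with the distance to $P$ as time.

A Hardy-type inequality absorbs the cross term, with an explicit small parameter. At strong coupling this parameter is $O(\alpha^{-1})$ for $|P|\sim\alpha^2$. The smallness relies on the fact that the electron rarely has momentum of order $\alpha^2$. We can therefore remove all phonons in a ball of radius of order $\alpha^2$ around $P$. On the remaining states, the error $O(\alpha^{-w})$ in [BS] is harmless.

For Theorem 1.2 we combine the same inequality with positivity. Normalized by its vacuum component, the ground state converges as $|P|\uparrow P_c$, apart from one explicit singular term.

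Section 2 collects the inputs. Section 3 proves the Hardy-type inequality, and Section 4 treats states with no phonon near $P$. Theorem 1.1 is proved in Section 5. Section 6 studies the ground state near $P_c$, and Section 7 completes the proof of Theorem 1.2.

## 2. Preliminaries

### 2.1. Fock space and quadratic forms

We regard a vector $\xi=(\xi^{(n)})_{n\ge0}$ of the Fock space $\mathcal F$ as a function of finite configurations of phonon momenta. Thus $|\xi|$ and $\xi\ge0$ are meant pointwise, and
$$(a(k)\xi)^{(n)}=\sqrt{n+1}\,\xi^{(n+1)}(k,\cdot).$$
We write $B[\xi]$ and $B[\eta,\xi]$ for the forms of an operator $B$. Put

$$p_Q=Q-P_{\rm f},\qquad K(Q)=\tfrac12p_Q^2+\mathcal N,\qquad\mathcal Q=\mathcal D(|P_{\rm f}|)\cap\mathcal D(\mathcal N^{1/2}).$$

On its form domain $\mathcal Q$, the Hamiltonian is given by

$$H(Q)[\xi]=K(Q)[\xi]-2\operatorname{Re}\int g(k)\langle\xi,a(k)\xi\rangle\,dk .$$

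The integral converges absolutely by Lemma 2.1 below. In particular $H(Q)[|\xi|]\le H(Q)[\xi]$. We abbreviate

$$h(q)=E(q)-E_0\in[0,1],\qquad A_P=H(P)-E_*,$$
$$T(Q)=H(Q)-E_0+1\ge1,\qquad\|\xi\|_Q^2=T(Q)[\xi].$$

Radial functions are also written as functions of $|q|$.

Let $H_L(Q)$ be the Hamiltonian with coupling $g_L=g\mathbf 1_{|k|\le L}$. We call a phonon *outer* if $|k|>L$, and $\mathcal N_L$ counts the outer phonons. Let $e_L(Q)\ge E(Q)$ be the infimum of $H(Q)[\xi]$ over normalized $\xi$ with $\mathcal N_L\xi=0$. Outer phonons are conserved by $H_L(Q)$. On the sector with outer momenta $k_1,\dots,k_n$ we therefore have

$$H_L(Q)\ge n+e_L\Bigl(Q-\sum_ik_i\Bigr)\ge n+E\Bigl(Q-\sum_ik_i\Bigr).\tag{2.1}$$

The following version of the Lieb–Yamazaki bound [LY] is proved in Appendix A. Unless stated otherwise, $C$ denotes a numerical constant.

**Lemma 2.1.** *For $\xi\in\mathcal Q$, $Q\in\mathbb R^3$ and $L>0$,*
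$$I_L(\xi):=\int_{|k|>L}g(k)\langle|\xi|,a(k)|\xi|\rangle\,dk\le C\sqrt{\alpha/L}\;\bigl\||p_Q|\mathbf 1_{|p_Q|>L/2}\,\xi\bigr\|\,\bigl\|(\mathcal N_L+1)^{1/2}\xi\bigr\|.\tag{2.2}$$
*Consequently,*
$$\pm(H(Q)-H_L(Q))\le C\sqrt{\alpha/L}\,(K(Q)+1),\qquad\pm\Phi(g)\le C\sqrt\alpha\,(K(Q)+1),\tag{2.3}$$
$$K(Q)\le2(H(Q)-E_0)+C(1+\alpha^2).\tag{2.4}$$

### 2.2. Required inputs

We use the following results from the literature.

**(I1)** The essential spectrum of $H(P)$ is $[E_*,\infty)$ [LMM, Lemma 1.1]. For $|P|<P_c$, the energy $E(P)$ is a simple isolated eigenvalue, and it and its eigenprojection are real-analytic in $P$ [DS, Lemma 4.1].

**(I2)** The continuous radial function $E$ is non-decreasing, is strictly increasing on $[0,P_c)$, and is concave as a function of $|P|^2$. One has $h(q)\le|q|^2/(2m_{\rm eff})$, with asymptotic equality as $q\to0$, and $1<m_{\rm eff}<\infty$ [Po1, Theorem 1, Corollary 7]. In particular $P_c\ge\sqrt{2m_{\rm eff}}$, and
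$$h(q)\ge h(Q)\,|q|^2/|Q|^2\qquad(|q|\le|Q|).\tag{2.5}$$

**(I3)** There is a measure $\mu$ on $[0,\infty)^2$, not concentrated on $\{x=0\}$, such that for $z<E(P)$
$$\langle\Omega,(H(P)-z)^{-1}\Omega\rangle^{-1}=\bigl(\tfrac12|P|^2-z\bigr)\Bigl(1-\int e^{-|P|^2x+zt}\,d\mu(x,t)\Bigr).$$
For $|P|<P_c$ and $z=E(P)$, the integral equals $1$ [Po1, Proposition 3, Corollary 7].

**(I4)** There is $w>0$ such that $m_{\rm eff}=m_{\rm LP}\alpha^4(1+O(\alpha^{-w}))$ as $\alpha\to\infty$ [BS, Br]. Moreover, put $\Lambda=2\alpha(\sqrt2\alpha)^{5/6}$. For large $\alpha$ and $|P|\le2\sqrt{2m_{\rm LP}}\,\alpha^2$,
$$e_\Lambda(P)\ge E_0+\frac{|P|^2}{2m_{\rm LP}\alpha^4}-C\alpha^{-w}.\tag{2.6}$$
This is [BS, Theorem 2.1], in the form with a sharp cutoff stated directly after that theorem, combined with the upper bound on $E_0$ from [MMS]. Appendix A gives the change of units. We may and do assume $w\le5/12$.

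### 2.3. Pull-through formula and positivity

**Lemma 2.2.** *Let $z\in\mathbb R$ and $\xi\in\mathcal D(H(Q))$, and suppose that $\eta=(H(Q)-z)\xi\in\mathcal D(\mathcal N^{1/2})$. Then, for almost every $k$, we have $a(k)\xi\in\mathcal D(H(Q-k))$ and*
$$(H(Q-k)+1-z)\,a(k)\xi=a(k)\eta+g(k)\xi .$$

*Proof.* Changing $z$ adds to $\eta$ a multiple of $\xi\in\mathcal D(\mathcal N^{1/2})$. We may thus take $z$ so negative that the Neumann series in $\Phi(g)$ converges in every fiber. By linearity we may take $\eta\ge0$.

Put $R=(K(Q)-z)^{-1}$ and $R'=(K(Q-k)+1-z)^{-1}$. Then $\xi=\sum_n(R\,\Phi(g))^nR\eta$, and all kernels are non-negative. By Tonelli's theorem we can apply the relations $a(k)R=R'a(k)$ and $a(k)\Phi(g)=\Phi(g)a(k)+g(k)$ term by term and resum. The result is
$$a(k)\xi=\sum_n(R'\Phi(g))^nR'\bigl(a(k)\eta+g(k)\xi\bigr),$$
which is the claim. ∎

**Lemma 2.3.** *For $0\le\xi\in\mathcal Q$, put $\ell_j(\xi)=\langle g_L^{\otimes j},\xi^{(j)}\rangle$. Then*
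$$\ell_j(\xi)\le C\bigl(\xi^{(0)}+(H(P)-E(P))[\xi]^{1/2}\bigr),$$
*where $C$ depends on $\alpha$, $j$, $L$ and an upper bound for $|P|$.*

*Proof.* The operator $K(P)$ is bounded on the support of $g_L^{\otimes j}$. Dropping non-positive terms gives
$$(H(P)-E(P))[g_L^{\otimes j},\xi]\le C\ell_j(\xi)-\sqrt{j+1}\,\ell_{j+1}(\xi).$$
By the Cauchy–Schwarz inequality, the left side is at least $-C(H(P)-E(P))[\xi]^{1/2}$. Induction on $j$ finishes the proof. ∎

If $\Psi$ is a ground state, then so is $|\Psi|$, and Lemma 2.3 shows that $\Psi^{(0)}\ne0$. This recovers the known fact that a ground state is unique and can be chosen non-negative. We make this choice from now on.

## 3. The phonon nearest to $P$

Fix $P\ne0$. Let $\Pi_\rho=\Pi_\rho^P$ be the projection onto configurations with no phonon in the open ball $B_\rho(P)$, and let $\Pi_0=1$. For $\xi\in\mathcal Q$ and a given radius $\lambda>0$, define

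$$u_\xi(q)=\Pi_{|q|}\,a(P-q)\xi,\qquad\mathcal E(\xi)=\int_{|q|<\lambda}(H(q)-E_0)[u_\xi(q)]\,dq .$$

This section proves the following inequality.

**Proposition 3.1.** *There are numerical constants $\theta_0\in(0,1]$ and $C$ with the following property. Let $0<\lambda\le|P|/2$ and $M,\varepsilon>0$. Suppose that*
$$h(q)\ge|q|^2/M\quad(|q|\le\lambda),\qquad\mathbf 1_{|p_Q|\ge|P|/4}\le\varepsilon\,T(Q)\quad(Q\in\mathbb R^3),\tag{3.1}$$
*and that $\theta:=\varepsilon\alpha M\lambda/|P|^2\le\theta_0$. Then, for all $\xi\in\mathcal Q$,*
$$A_P[\xi]\ge A_P[\Pi_\lambda\xi]+\tfrac12\mathcal E(\xi)-C\theta\,\|\Pi_\lambda\xi\|_P^2 .$$

The second condition in (3.1) always holds with $\varepsilon=1$. We begin with two exact identities.

**Lemma 3.2.** *Let $0\le\rho'<\rho$, $\eta\in\mathcal F$, $\xi\in\mathcal Q$ and $Q\in\mathbb R^3$. Then $u_\xi(q)\in\mathcal Q$ for almost every $q$, and*
$$\langle\eta,(\Pi_{\rho'}-\Pi_\rho)\xi\rangle=\int_{\rho'<|q|<\rho}\langle u_\eta(q),u_\xi(q)\rangle\,dq,\tag{3.2}$$
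$$H(Q)[\xi]=H(Q)[\Pi_\rho\xi]+\int_{|q|<\rho}\Bigl\{(H(Q-P+q)+1)[u_\xi(q)]-2g(P-q)\operatorname{Re}\langle u_\xi(q),\xi\rangle\Bigr\}dq.\tag{3.3}$$

*Proof.* Almost every non-empty configuration has a unique phonon nearest to $P$. In the $n$-phonon sector there are $n$ choices for its label, and this factor is supplied by the two annihilation operators. This proves (3.2).

Removing a phonon of momentum $P-q$ turns $p_Q$ into $p_{Q-P+q}$ and $\mathcal N$ into $\mathcal N+1$. Hence (3.2) gives the free part of (3.3). It also shows that $u_\xi(q)\in\mathcal Q$ almost everywhere.

The interaction is an absolutely convergent integral over pairs of configurations $(X,X\cup\{k\})$. There are three cases.

- If $X\cup\{k\}$ does not meet $B_\rho(P)$, the pair contributes to $H(Q)[\Pi_\rho\xi]$.
- If it does and its nearest phonon $P-q$ belongs to $X$, the pair contributes to the interaction term of $H(Q-P+q)[u_\xi(q)]$.
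- Otherwise $k=P-q$ is itself the nearest phonon, and we obtain the last term of (3.3). ∎

Assume now (3.1), and put $\bar g=\sqrt\alpha/|P|$. Then $g\le\bar g$ on $B_\lambda(P)$, and $\theta=\varepsilon\bar g^2M\lambda$. If $|Q-Q'|\ge|P|/2$, then on each configuration one of $|p_Q|$ and $|p_{Q'}|$ is at least $|P|/4$. It follows that

$$|\langle\eta,\zeta\rangle|\le2\sqrt\varepsilon\,\|\eta\|_Q\,\|\zeta\|_{Q'}\qquad(|Q-Q'|\ge|P|/2).\tag{3.4}$$

Fix $\xi$, and write $u=u_\xi$ and $W(q)=(H(q)-E_0)[u(q)]$. Since $H(q)-E_0\ge h(q)$ and $h\le1$,

$$\|u(q)\|_q^2\le2M\,W(q)/|q|^2\qquad(|q|<\lambda).\tag{3.5}$$

The next lemma controls the second-nearest phonon. Put $v(q,q')=u_{u(q)}(q')$.

**Lemma 3.3.** *For $\rho\le\lambda$ and almost every $|q|<\rho$,*
$$V(q,\rho):=\int_{|q'|<\rho}\|v(q,q')\|^2_{q+q'-P}\,dq'\le C\,W(q)\Bigl(1+\frac{\theta\rho^2}{|q|^2}\Bigr).$$

*Proof.* Apply (3.3) to the vector $u(q)$ in the fiber $Q=q$, and subtract $E_0\|u(q)\|^2$. The term $(H(q)-E_0)[\Pi_\rho u(q)]$ is non-negative. By (3.4), the finite quantity $V=V(q,\rho)$ therefore satisfies
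$$V\le W(q)+2\bar g\int_{|q'|<\rho}|\langle v(q,q'),u(q)\rangle|\,dq'\le W(q)+C\sqrt\varepsilon\,\bar g\,\rho^{3/2}\,V^{1/2}\|u(q)\|_q .$$
Thus $V\le2W(q)+C\varepsilon\bar g^2\rho^3\|u(q)\|_q^2$. Now insert (3.5). ∎

*Proof of Proposition 3.1.* Write $\mathcal E=\mathcal E(\xi)$. By (3.3) with $Q=P$ and $\rho=\lambda$,
$$A_P[\xi]\ge A_P[\Pi_\lambda\xi]+\mathcal E-2\bar g\int_{|q|<\lambda}|\langle u(q),\xi\rangle|\,dq .$$
Since $u(q)=\Pi_{|q|}u(q)$, identity (3.2) gives
$$\langle u(q),\xi\rangle=\langle u(q),\Pi_\lambda\xi\rangle+\int_{|q|<|q'|<\lambda}\langle v(q,q'),u(q')\rangle\,dq'.$$
For the first term, (3.4), (3.5) and $\int_{|q|<\lambda}|q|^{-2}dq=4\pi\lambda$ yield
$$\bar g\int_{|q|<\lambda}|\langle u(q),\Pi_\lambda\xi\rangle|\,dq\le C\sqrt\theta\;\mathcal E^{1/2}\,\|\Pi_\lambda\xi\|_P .$$

In the second term we apply (3.4) with the fibers $q+q'-P$ and $q'$, which differ by $P-q$. Restrict $q'$ to a shell $\rho/2\le|q'|<\rho$, where $\rho=2^{-j}\lambda$. By (3.5) and Lemma 3.3, this shell contributes at most
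$$C\bar g\sqrt\varepsilon\;\frac{\sqrt{M\mathcal E}}{\rho}\int_{|q|<\rho}V(q,\rho)^{1/2}dq\le C\bar g\sqrt\varepsilon\;\frac{\sqrt{M\mathcal E}}{\rho}\;\mathcal E^{1/2}\rho^{3/2}=C\,2^{-j/2}\sqrt\theta\;\mathcal E .$$
The sum over $j\ge0$ is at most $C\sqrt\theta\,\mathcal E$. Young's inequality and a small choice of $\theta_0$ complete the proof. ∎

## 4. States with no phonon near $P$

We next bound the energy on the range of $\Pi_\lambda$. The first proposition follows the sector decomposition in [Sch, Section 6].

**Proposition 4.1.** *Suppose that $\pm(H(Q)-H_L(Q))\le\tau\,T(Q)$ for all $Q$. Then*
$$(1+\tau)(1+h(Q))\ge\min\{e_L(Q)-E_0+1,\;2\},\tag{4.1}$$
$$(1+\tau)\|\xi\|_P^2\ge\min\{e_L(P)-E_0+1,\;2+h(\lambda)\}\,\|\xi\|^2\qquad(\xi\in\Pi_\lambda\mathcal Q).\tag{4.2}$$

*Proof.* We have $(1+\tau)T(Q)\ge H_L(Q)-E_0+1$, so (4.1) follows from (2.1). For (4.2), the sector with no outer phonon gives $e_L(P)-E_0+1$. A single outer phonon satisfies $|P-k|\ge\lambda$ and gives at least $2+h(\lambda)$. Two or more give at least $3$. ∎

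At strong coupling, (2.3) and (2.4) are too weak to provide a small $\tau$ or $\varepsilon$. The next estimate supplies both. A related cutoff estimate for vectors in the operator domain appears in [FS]; here we need a form bound.

**Proposition 4.2.** *For large $\alpha$, all $L\ge\alpha^{3/2}$ and all $Q$,*
$$\mathbf 1_{|p_Q|>L}\le CL^{-2}\,T(Q),\qquad\pm(H(Q)-H_{2L}(Q))\le C\sqrt{\alpha/L}\;T(Q).$$

*Proof.* Let $\|\xi\|_Q=1$. For any $L>0$, put $I_L=I_L(\xi)$ and
$$Y_L=\bigl((p_Q^2+\mathcal N)\mathbf 1_{|p_Q|>L}\bigr)[\xi].$$
By (2.4), $Y_L\le C\alpha^2$.

From (2.1) we have $H_L(Q)\ge E_0+\mathcal N_L$. Hence $\|(\mathcal N_L+1)^{1/2}\xi\|^2\le1+2I_L$. Inserting this into (2.2) and solving for $I_L$ gives
$$I_L\le C\sqrt{\alpha/L}\,(1+Y_{L/2})\qquad(L\ge\alpha).\tag{4.3}$$

Now split $\xi=\xi'+\xi''$ with $\xi'=\mathbf 1_{|p_Q|>2L}\,\xi$. Only the interaction couples the two parts. Phonons with $|k|>L$ contribute at most $I_L$ to $|H(Q)[\xi',\xi'']|$. If $|k|\le L$, both configurations involved have $|p_Q|>L$. These phonons therefore contribute at most
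$$\|g_L\|\,\|\mathcal N^{1/2}\mathbf 1_{|p_Q|>L}\xi\|\,\|\mathbf 1_{|p_Q|>L}\xi\|\le C\sqrt{\alpha/L}\;Y_L .$$
Furthermore, $(H(Q)-E_0)[\xi'']\ge0$. If $L\ge C\alpha$ with $C$ large, then (2.4) gives $(H(Q)-E_0)[\xi']\ge Y_{2L}/8$. Together with (4.3), this shows
$$Y_{2L}\le C+C\sqrt{\alpha/L}\;Y_{L/2}\qquad(L\ge C\alpha).$$

Start at any $L\ge\alpha^{3/2}$ and iterate this inequality eight times. Each step gains a factor $C\alpha^{-1/4}$, so the bound $C\alpha^2$ improves to $Y_L\le C$. This proves the first claim. The second then follows from (4.3). ∎

## 5. The position of $P_c$

On every state, $A_P[\xi]=\|\xi\|_P^2-2\|\xi\|^2$. Proposition 3.1 therefore gives the following criterion, with a numerical constant $C_1$.

**(C)** *Assume (3.1) and $\lambda\le|P|/2$. If $\|\xi\|_P^2\ge(2+\delta)\|\xi\|^2$ on $\Pi_\lambda\mathcal Q$ and $C_1\theta\le\delta\le1$, then $A_P\ge0$, and hence $P_c\le|P|$.*

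Indeed, the hypothesis gives $A_P[\Pi_\lambda\xi]\ge\frac\delta3\|\Pi_\lambda\xi\|_P^2$.

*Proof of Theorem 1.1(b).* Put $Q_0=\sqrt{2m_{\rm LP}}\,\alpha^2$. The lower bound on $P_c$ follows from (I2) and (I4).

The cutoff $\Lambda$ in (I4) is of order $\alpha^{11/6}$. By Proposition 4.2, Proposition 4.1 applies with $L=\Lambda$ and $\tau=C\alpha^{-5/12}$. From (4.1) and (2.6) we obtain $h(Q_0)\ge\frac12$ for large $\alpha$. By (2.5) we may thus take
$$\lambda=Q_0/2,\qquad M=2Q_0^2,$$
and we have $h(\lambda)\ge\frac18$.

Let $|P|^2=Q_0^2(1+\kappa\alpha^{-w})$, where $\kappa$ is a large constant. Proposition 4.2 with $L=|P|/5$ gives (3.1) with $\varepsilon=C\alpha^{-4}$. Hence
$$\theta\le C\,\alpha^{-4}\cdot\alpha\cdot\alpha^4\cdot\alpha^2\cdot\alpha^{-4}=C\alpha^{-1}.$$
By (4.2) and (2.6), the hypothesis of (C) holds with $\delta=\frac12\kappa\alpha^{-w}$, once $\kappa$ and then $\alpha$ are large. This proves $P_c\le Q_0(1+C\alpha^{-w})$. ∎

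*Proof of Theorem 1.1(a).* In view of part (b), (I2) and (I4), it remains to bound $P_c$ uniformly on a range $0<\alpha\le\alpha_1$. In this proof, all choices depend only on $\alpha_1$.

By (2.3) and (2.4), we can fix $L$ so that Proposition 4.1 applies with $\tau=\frac1{10}$. In the absence of outer phonons we have $|P_{\rm f}|\le L\mathcal N$, and therefore
$$K(Q)\ge\min\{|Q|^2/8,\;|Q|/(2L)\}.$$
By (2.4), there is thus $Q_0$ such that $e_L(Q)\ge E_0+2$ for $|Q|\ge Q_0$. Now (4.1) gives $h(Q_0)\ge\frac45$.

Take $\lambda=Q_0$, $M=2Q_0^2$, $\varepsilon=1$ and $|P|\ge2Q_0$. By (4.2) we may choose $\delta=\frac12$. Since $\theta\le2\alpha_1Q_0^3/|P|^2$, criterion (C) applies as soon as $|P|$ exceeds a constant. ∎

*Proof of Theorem 1.1(c).* Let $\alpha$ be small, $1\le|P|\le2$ and $\lambda=\alpha^{1/6}$. By (2.3), analytic perturbation theory in $\sqrt\alpha$ applies and gives $E_0=-\sqrt2\,\alpha+O(\alpha^2)$. The same bound gives $h(1)\ge\frac14$. Proposition 3.1 thus holds with $M=4$, $\varepsilon=1$ and $\theta\le4\alpha^{7/6}$. We shall use
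$$\int\frac{2g(k)^2}{|P-k|^2}\,dk=\frac{\pi\alpha}{|P|},\qquad F(s):=\frac{s^2}2-1+\sqrt2\,\alpha-\frac{\pi\alpha}s .$$

Write $\Pi_\lambda\xi=c\,\Omega+\eta$ with $\eta\perp\Omega$, and put $\beta=(K(P)-1)[\eta]$. On the support of $\eta$ we have $K(P)-1\ge\lambda^2/2$. Hence
$$(K(P)+1)[\eta]\le5\lambda^{-2}\beta,\qquad\Bigl|\int g\,\eta^{(1)}\Bigr|^2\le\frac{\pi\alpha}{|P|}\,\beta .$$
Proposition 3.1 and (2.3) now give
$$A_P[\xi]\ge\Bigl(\frac{|P|^2}2-1-E_0-C\alpha^{7/6}\Bigr)|c|^2-2|c|\sqrt{\frac{\pi\alpha\beta}{|P|}}+(1-C\alpha^{1/6})\beta\ge\bigl(F(|P|)-C\alpha^{7/6}\bigr)|c|^2 .$$

Conversely, let $f(k)=2g(k)|P-k|^{-2}\mathbf 1_{|P-k|>\lambda}$. Then $\|f\|^2\le C\alpha/\lambda$, and
$$A_P[\Omega+a^*(f)\Omega]=\frac{|P|^2}2-1-E_0-\int gf-E_0\|f\|^2\le F(|P|)+C\alpha^{7/6}.$$
Finally, $F'\ge1$ on $[1,2]$, and $F$ vanishes at $\sqrt2+(\frac\pi2-1)\alpha+O(\alpha^2)$. The two bounds therefore prove the claim. ∎

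## 6. The ground state near $P_c$

From now on $\alpha$ is fixed, and constants may depend on it. They are uniform for $1\le|P|\le P_c$. By (I1), we can choose $r\le\frac12$ such that for $|q|\le r$ the vector $\psi_q\ge0$ is Lipschitz in $q$, the gap above $E(q)$ is uniformly positive, and $h(q)\le\frac12$. By (2.5), $h(q)\ge c|q|^2$ on this ball.

For $|P|<P_c$, let $\Psi=\Psi_P$ be the ground state normalized by $\Psi^{(0)}=1$. Put $\Delta=E_*-E(P)$ and $u=u_\Psi$. Our aim is the following statement.

**Proposition 6.1.** *As $|P|\uparrow P_c$ along a ray, $\sqrt\Delta\,\|\Psi_P\|^2$ converges to a limit in $(0,\infty)$, and $\langle\Psi_P,p_P\Psi_P\rangle$ converges in $\mathbb R^3$.*

We first show that the energy controls everything except finitely many phonons of bounded momentum.

**Lemma 6.2.** *There are $\lambda\in(0,r]$, $c>0$ and $L,J<\infty$ such that, with $\chi=\mathbf 1_{\mathcal N\le J,\;\mathcal N_L=0}$,*
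$$c\bigl(\|\Pi_\lambda\xi\|_P^2+\mathcal E(\xi)\bigr)\le A_P[\xi]+2\|\chi\Pi_\lambda\xi\|^2\qquad(\xi\in\mathcal Q,\ 1\le|P|\le P_c).$$

*Proof.* For $L\ge P_c+1$, (2.1) gives
$$H_L(P)-E_0+1\ge2+h(1)-2\cdot\mathbf 1_{\mathcal N_L=0}\ge2+h(1)-2\chi-2\mathcal N/J .$$
By (2.3) and (2.4), we can choose $L$ and $J$ so large that
$$\bigl(1+\tfrac14h(1)\bigr)T(P)+2\chi\ge2+h(1).$$
Since $h(1)>0$, it follows that $A_P=T(P)-2\ge c_0T(P)-2\chi$ for some $c_0>0$. Apply this to $\Pi_\lambda\xi$ in Proposition 3.1, with $\varepsilon=1$. Then $\theta\le C\lambda$, and a small $\lambda$ gives the claim. ∎

We keep $\lambda$, $L$ and $J$ fixed. For $\rho\le\lambda$, put
$$n_\rho(\eta)=\operatorname*{ess\,sup}_{k\in B_\rho(P)}\|a(k)\eta\|.$$

**Lemma 6.3.** *For $1\le|P|<P_c$ and $\rho\le\lambda$,*
$$\|\Pi_\lambda\Psi\|_P^2+\int_{|q|<\lambda}|q|^2\|u(q)\|^2dq\le C,\qquad|\langle\eta,(1-\Pi_\rho)\Psi\rangle|\le C\rho^{1/2}n_\rho(\eta).\tag{6.1}$$
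*Moreover, for almost all $k_1,\dots,k_j$ outside $B_{\lambda/2}(P)$,*
$$\Psi^{(j)}(k_1,\dots,k_j)\le C_j\,g(k_1)\cdots g(k_j).\tag{6.2}$$

*Proof.* Let $S=\|\chi\Pi_\lambda\Psi\|\ge1$. Since $A_P[\Psi]<0$, Lemma 6.2 gives the first bound in (6.1) with $CS^2$ in place of $C$. By (3.2) and Cauchy–Schwarz, the second bound follows with $CS$ in place of $C$. In particular,
$$|\langle\eta,\Psi\rangle|\le CS\,\bigl(\|\eta\|+n_\lambda(\eta)\bigr).\tag{6.3}$$

Put $R(k_1,\dots,k_i)=(H(P-k_1-\dots-k_i)+i-E(P))^{-1}$. Its norm is at most $1$ for $i\ge2$. For $i=1$ and $k_1\notin B_{\lambda/2}(P)$, it is at most $1/h(\lambda/2)$. Repeated use of Lemma 2.2 gives
$$a(k_1)\cdots a(k_j)\Psi=R(k_1,\dots,k_j)\sum_ig(k_i)\prod_{l\ne i}a(k_l)\,\Psi .$$
Therefore $\sqrt{j!}\,\Psi^{(j)}/\prod_i g(k_i)$ is the sum, over all orderings of the momenta, of $\langle\eta,\Psi\rangle$ with
$$\eta=R(k_1)R(k_1,k_2)\cdots R(k_1,\dots,k_j)\,\Omega .$$
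For each of these resolvents $R$, Lemma 2.2 gives $\|a(k)R\zeta\|\le\|a(k)\zeta\|+g(k)\|R\zeta\|$. Hence $\|\eta\|+n_\lambda(\eta)\le C_j$. By (6.3), the bound (6.2) holds with $C_jS$ in place of $C_j$.

Combining this with Lemma 2.3, we find
$$S^2\le CS\sum_{j\le J}\ell_j(\Psi)\le CS .$$
Thus $S\le C$, which proves all the claims. ∎

We can now isolate the singular part of $\Psi$.

**Lemma 6.4.** *Put $b_P=g(P)\langle\psi_0,\Psi\rangle$. Then $c\le b_P\le C$, and for almost every $|q|<\lambda$,*
$$u(q)=f(q)\,\Pi_{|q|}\psi_q+y(q),\qquad f(q)=\frac{b_P+O(|q|)}{h(q)+\Delta},\qquad\|(1+|p_q|)y(q)\|\le C|q|^{-1/2}.$$
*Moreover, for $\rho\le\lambda$,*
$$\|u(q)\|\le C|q|^{-2},\qquad\|(1+|p_P|)\Pi_\rho\Psi\|^2\le C/\rho .\tag{6.4}$$

*Proof.* By Lemma 2.2,
$$a(k)\psi_q=g(k)\bigl(H(q-k)+1-E(q)\bigr)^{-1}\psi_q ,$$
and the resolvent has norm at most $2$. By (2.4) and the resolvent identity, it is Lipschitz in $q$, uniformly in $k$. Hence $n_\lambda(\psi_q)\le C$ and $n_\lambda(\psi_q-\psi_0)\le C|q|$. Now (6.3) gives
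$$b_P\le C,\qquad g(P-q)\langle\psi_q,\Psi\rangle=b_P+O(|q|).$$
Positivity gives $b_P\ge g(P)\psi_0^{(0)}\ge c$.

Lemma 2.2 also gives $u(q)=g(P-q)\,\Pi_{|q|}(H(q)-E_0+\Delta)^{-1}\Psi$. Let $R^\perp$ be the part of this resolvent on $\psi_q^\perp$. The asserted decomposition holds with
$$y(q)=g(P-q)\,\Pi_{|q|}R^\perp\Psi .$$

To estimate $y(q)$, take a unit vector $\zeta=\Pi_{|q|}\zeta$ with bounded particle number and compact support. Put $\zeta'=(1+|p_q|)\zeta$ and $\eta=R^\perp\zeta'$. The uniform gap and (2.4) give $\|\eta\|+|\langle\psi_q,\zeta'\rangle|\le C$. We have
$$(H(q)-E_0+\Delta)\eta=\zeta'-\langle\psi_q,\zeta'\rangle\psi_q ,$$
and $a(k)\zeta'=0$ for $k\in B_{|q|}(P)$. Lemma 2.2 thus yields $n_{|q|}(\eta)\le C$. By (6.1) and $\|\Pi_{|q|}\Psi\|\ge1$, we obtain $|\langle\eta,\Psi\rangle|\le C\|\Pi_{|q|}\Psi\|$. Taking the supremum over $\zeta$ gives
$$\|(1+|p_q|)y(q)\|\le C\|\Pi_{|q|}\Psi\|.\tag{6.5}$$

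By (3.2) and (6.1), $\|\Pi_\rho\Psi\|\le C/\rho$. Since $|f(q)|\le C|q|^{-2}$, (6.5) gives $\|(1+|p_q|)u(q)\|\le C|q|^{-2}$. Using (3.2) once more proves (6.4). Inserting (6.4) into (6.5) gives the bound on $y$. ∎

**Lemma 6.5.** *Let $|P_*|=P_c$ and $0<\rho\le\lambda$. Then $\Pi^P_\rho\Psi_P$ converges in $\mathcal F$ as $P\to P_*$ with $|P|<P_c$.*

*Proof.* Put $\sigma=|P-P_*|^{1/2}$ and $\xi_P=\Pi^P_\sigma\Psi_P$. Testing the eigenvalue equation with $\xi_P$ and using (6.4), we get
$$(H(P)-E(P))[\xi_P]=\int_{|q|<\sigma}g(P-q)\langle\xi_P,u(q)\rangle\,dq\le C\sigma^{1/2}.$$
Next, $H(P_*)-H(P)=(P_*-P)\cdot p_P+\frac12\sigma^4$, and $E(P)\le E_*$. By (6.4) again,
$$0\le A_{P_*}[\xi_P]\le C\sigma^{1/2}+C\sigma\to0 .$$

Let $D=\xi_P-\xi_{P'}$, where both $P$ and $P'$ tend to $P_*$. The form $A_{P_*}$ is non-negative, so
$$A_{P_*}[|D|]\le A_{P_*}[D]\to0 .$$
Since $D^{(0)}=0$, Lemma 2.3 at $P_*$ gives $\ell_j(|D|)\to0$ for every $j$. By (6.2),
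$$\|\chi\Pi^{P_*}_\lambda D\|^2\le C\sum_{j\le J}\ell_j(|D|)\to0 .$$
Lemma 6.2 at $P_*$ and (3.2) now show that $\Pi^{P_*}_{\rho/2}D\to0$. Thus $\Pi^{P_*}_{\rho/2}\xi_P$ converges.

For $P$ close to $P_*$ we have $B_\sigma(P)\subset B_{\rho/2}(P_*)\subset B_\rho(P)$. Hence $\Pi^P_\rho\Psi_P=\Pi^P_\rho\,\Pi^{P_*}_{\rho/2}\xi_P$. The claim follows because $\Pi^P_\rho\to\Pi^{P_*}_\rho$ strongly. ∎

*Proof of Proposition 6.1.* We have
$$\|(1-\Pi_{|q|})\psi_q\|\le C|q|^{3/2}n_\lambda(\psi_q),\qquad\langle\psi_q,p_q\psi_q\rangle=\nabla h(q).$$
Lemma 6.4 therefore gives
$$\|u(q)\|^2=f(q)^2+O(|q|^{-5/2}),\qquad\langle u(q),p_qu(q)\rangle=f(q)^2\,\nabla h(q)+O(|q|^{-5/2}).\tag{6.6}$$

By (6.1), $\langle\psi_0,\Psi\rangle=\langle\psi_0,\Pi_\rho\Psi\rangle+O(\rho^{1/2})$, uniformly in $P$. Lemma 6.5 thus shows that $b_P$ converges to some $b>0$. From (3.2) and (6.6),
$$\|\Psi\|^2=b_P^2\int_{|q|<\lambda}\frac{dq}{(h(q)+\Delta)^2}+O\bigl(\log(2/\Delta)\bigr).$$
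Substituting $q=\sqrt\Delta\,x$ and using dominated convergence, we obtain
$$\sqrt\Delta\,\|\Psi\|^2\to b^2\int\frac{dx}{(|x|^2/(2m_{\rm eff})+1)^2}=\pi^2(2m_{\rm eff})^{3/2}\,b^2 .$$

For the second claim, note that $\nabla h$ is odd and of size $O(|q|)$. The term $b_P^2(h+\Delta)^{-2}\nabla h$ therefore integrates to zero over $\{|q|<\rho\}$, and the rest of $f^2\nabla h$ is $O(|q|^{-2})$. By (3.2) and (6.6),
$$\langle\Psi,p_P\Psi\rangle=\langle\Pi_\rho\Psi,p_P\Pi_\rho\Psi\rangle+O(\rho^{1/2}),$$
uniformly in $P$. For fixed $\rho$, the first term on the right converges by Lemma 6.5 and (6.4). Letting $\rho\to0$ finishes the proof. ∎

## 7. Completing the picture at the threshold

*Proof of Theorem 1.2.* For $|P|<P_c$, a ground state exists by (I1). Suppose that $\Psi\ge0$ is a ground state at some $|P|\ge P_c$, with $\Psi^{(0)}=1$. Lemma 2.2 gives
$$(H(q)-E_0)\,a(P-q)\Psi=g(P-q)\Psi .$$
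Pairing with $\psi_q$, we find for almost every small $q$ that
$$h(q)\,\|a(P-q)\Psi\|\ge g(P-q)\,\psi_q^{(0)}\ge c>0 .$$
Since $h(q)\le|q|^2/2$, the function $k\mapsto\|a(k)\Psi\|$ is not square integrable. This contradicts $\Psi\in\mathcal D(\mathcal N^{1/2})$.

Now let $s=|P|<P_c$. We have $Z(s)=\|\Psi_P\|^{-2}$, and the Feynman–Hellmann formula gives
$$\frac{E'(s)}{Z(s)}=\frac P{|P|}\cdot\langle\Psi_P,p_P\Psi_P\rangle .$$
By Proposition 6.1, as $s\uparrow P_c$,
$$\frac{\sqrt\Delta}{Z}\to\gamma_1\in(0,\infty),\qquad\frac{E'}{Z}\to\gamma_2\in[0,\infty).\tag{7.1}$$

It remains to show that $\gamma_2>0$. Let $s<s'<P_c$. At momentum $s'$ and $z=E(s)$, the vacuum expectation of the resolvent is at least $Z(s')/(E(s')-E(s))$. Hence (I3) yields
$$\frac{E(s')-E(s)}{Z(s')}\ge\Bigl(\frac{s'^2}2-E(s)\Bigr)\int\bigl(e^{-s^2x}-e^{-s'^2x}\bigr)e^{E(s)t}\,d\mu .$$
We have $s'^2/2-E(s)\ge-E_0$ by (I2). Also $E_0<0$, because the vacuum has energy zero and is not an eigenvector. Divide by $s'-s$, let $s'\downarrow s$, and apply Fatou's lemma. This gives
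$$\frac{E'(s)}{Z(s)}\ge2s\,|E_0|\int x\,e^{-P_c^2x+E_0t}\,d\mu .$$
The last integral is positive and independent of $s$, so $\gamma_2>0$.

From (7.1),
$$-\frac d{ds}\sqrt\Delta=\frac{E'}{2\sqrt\Delta}\to\frac{\gamma_2}{2\gamma_1}.$$
Integrating up to $P_c$, where $\Delta=0$, we conclude that
$$E_*-E(P)\sim\Bigl(\frac{\gamma_2}{2\gamma_1}\Bigr)^2(P_c-|P|)^2,\qquad Z(P)\sim\frac{\gamma_2}{2\gamma_1^2}\,(P_c-|P|).$$
Finally, $E'(s)$ is asymptotic to a positive multiple of $P_c-s$ as $s\uparrow P_c$, while $E'=0$ for $s>P_c$. Hence $E$ is $C^1$ but not $C^2$ at $P_c$. ∎

## Appendix A. Form bounds and units

*Proof of Lemma 2.1.* Put $G=|p_Q|\mathbf 1_{|p_Q|>L/2}$. The values of $p_Q$ on the configurations $X$ and $X\cup\{k\}$ differ by $k$. For $|k|>L$ this implies
$$|k|\le2G(X)+2G(X\cup\{k\}).$$
Let $\phi(k)=g(k)|k|^{-1}\mathbf 1_{|k|>L}$, so that $\|\phi\|^2=2\alpha/(\pi L)$. Then
$$I_L(\xi)\le2\langle G|\xi|,a(\phi)|\xi|\rangle+2\langle a^*(\phi)|\xi|,G|\xi|\rangle\le4\|\phi\|\,\|G\xi\|\,\|(\mathcal N_L+1)^{1/2}\xi\|.$$
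This is (2.2), and it implies the first bound in (2.3).

For the second bound in (2.3), take $L=1$ and use $\|g_L\|^2=2\alpha L/\pi$. For (2.4), take $L=C\alpha$ so large that $\pm(H-H_L)\le\frac14(K+1)$. Then use $\pm\Phi(g_L)\le\frac14\mathcal N+4\|g_L\|^2$ and $E_0\le0$. ∎

**The units of [BS].** That paper uses the kinetic energy $-\Delta$, the form factor $(\sqrt2\pi|k|)^{-1}$, and commutation relations scaled by $\tilde\alpha^{-2}$. Put $\tilde\alpha=\sqrt2\,\alpha$ and dilate momenta by the factor $2\alpha$. Our Hamiltonian then becomes $\tilde\alpha^2$ times theirs, and their mass constant becomes $m_{\rm LP}/8$.

Their Theorem 2.1 holds for the cutoff $\tilde\alpha^{\frac45(1+\sigma)}$ with $0<\sigma<\frac19$, and for all momenta up to an arbitrary fixed multiple of $\tilde\alpha$. The choice $\sigma=\frac1{24}$ gives the cutoff $\Lambda$ in (I4). The momentum-independent terms in their lower bound agree with those in the upper bound on $E_0$ from [MMS], up to $O(\alpha^{-w})$ in our units. This gives (2.6).
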